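\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\KK}{\mathbb K}\newcommand{\OO}{\mathbb O}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Log canonical flips without resolution of singularities}
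\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct log canonical flips in dimension $d$ and characteristic $p>0$ whenever $d\le4$ or $p>(d+1)!$, without assuming resolution of singularities.
\end{abstract}
\maketitle

\section{Introduction}
The Minimal Model Program rests on the existence of flips. In characteristic zero they were constructed for klt pairs in \cite{BCHM} and for log canonical pairs in \cite{Bir12,HX13}. The proofs use vanishing theorems, which fail in characteristic $p$, and resolution of singularities, which is available there only up to dimension three.

For threefolds, flips exist when $p>5$ by \cite{HX15,Bir16,Wal}. Hacon and Witaszek \cite{HW5} settled the case $p=5$ for $\QQ$-factorial dlt pairs, and these results were carried over to mixed characteristic in \cite{BMP,XX}. For fourfolds, certain relative programs are constructed in \cite{HW4} for $p>5$, under the assumption that log resolutions exist.

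The purpose of this article is to obtain unconditional results in every dimension.

\begin{theorem}\label{main}
Let $(X,\Delta)$ be a log canonical pair of dimension $d$ over a perfect field of characteristic $p>0$, and let $f\colon X\to Z$ be a $(K_X+\Delta)$-flipping contraction. The flip of $f$ exists in each of the following cases:
\begin{enumerate}
\item $d\le4$;
\item $p>(d+1)!$;
\item $(X,\Delta)$ has a log resolution.
\end{enumerate}
\end{theorem}

Here $\Delta$ is a $\QQ$-divisor. Neither $\QQ$-factoriality nor $\rho(X/Z)=1$ is required. Case (1) contains \cite[Theorem 1.1]{HW5}.

Resolution is replaced by a property of \emph{lc places}. These are the valuation rings, of arbitrary rank, along which the log discrepancy vanishes; see Section \ref{s:places}.

\begin{theorem}\label{criterion}
Over an uncountable algebraically closed field of characteristic $p>0$, the flip of $f$ exists if every lc place of $(X,\Delta)$ is Abhyankar.
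\end{theorem}

\begin{theorem}\label{abhyankar}
Over an algebraically closed field of characteristic $p>(d+1)!$, every lc place of a $d$-dimensional log canonical pair is Abhyankar.
\end{theorem}

We do not reach the statement with no condition on $d$ and $p$. What is missing is Theorem \ref{abhyankar} for small $p$, which would follow from local uniformisation.

\subsection{The idea of the proof of Theorem \ref{main}}
We study the canonical algebra $\cR$ directly, with no reduction to pl-flips. Let a smooth point of $\Spec\cR$ tend to the vertex. The powers of its maximal ideal converge to a filtration of bounded colength that is stable under the Cartier operator. Such a filtration is governed by valuations of bounded log discrepancy. Counting sections against the colength shows that jets of sections are generated in bounded degree. This gives a Zariski decomposition of $K_X+\Delta$ (Section \ref{s:zariski}). The same filtrations control the curves on which the positive part is trivial, and semiampleness then follows from theorems of Keel and Koll\'ar (Section \ref{s:semiample}).

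Valuations of bounded log discrepancy can escape towards an lc place. The count survives thanks to an estimate transverse to that place (Proposition \ref{lipschitz}), which is where the Abhyankar property is used. To prove Theorem \ref{abhyankar}, we find a tamely ramified projection to affine space and use it to lower the log discrepancy of any valuation that is not Abhyankar.

Several ideas are borrowed. Our log discrepancy is Temkin's K\"ahler seminorm \cite{Tem}; see also \cite{Can}. Lemma \ref{shilov} adapts Berkovich's construction of multiplicative seminorms \cite{Ber}, and its rounding step is in the spirit of Shokurov's saturation \cite{Sho}. The constant $(d+1)!$ is Mumford's multiplicity bound \cite{Mum}. Degenerations of ideals and interpolation of filtrations come from the theory of local volumes \cite{BL,XZ}.

\section{Preliminaries}
We use the terminology of \cite{KM}. A \emph{valuation} is real valued, and is trivial on the ground field unless stated otherwise. A \emph{place} is a valuation ring of any rank containing the ground field. It is \emph{Abhyankar} if its graded ring has the same transcendence degree as the field. We write $v(M)=\inf_{g\in M}v(g)$ and $q=p^e$. The letter $C$ denotes constants that may change from line to line.

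\subsection{Log discrepancies}
Let $F$ be a function field of transcendence degree $n$ over a perfect field $k$. By \emph{coordinates} we mean a separating transcendence basis $x$. Every $g\in F$ has a unique expansion $g=\sum_{0\le\beta_i<q}x^\beta g_\beta^q$. Let $D_\alpha$ be the Hasse derivatives, and put $\dlog x=\bigwedge dx_i/x_i$. For a nonzero $r$-canonical form $\eta$ and a valuation $v$, possibly nontrivial on $k$, set
\[
A_\eta(v)=\sup_x\tfrac1r\,v\big(\eta/(\dlog x)^r\big).
\]
For a prime divisor $E$ this gives $A_\eta(\ord_E)=1+\frac1r\ord_E\eta$.

\begin{lemma}\label{components}
Let $\eps=A_{\dlog x}(v)$. Then
\[
v(x^\beta g_\beta^q)\ge v(g)-nq\eps,\qquad v(x^\alpha D_\alpha g)\ge v(g)-np|\alpha|\eps.
\]
If $\eps=0$, the initial forms of the $x_i$ are algebraically independent. This last assertion holds for places of any rank.
\end{lemma}
\begin{proof}
Replacing $x_i$ by $g$ multiplies $\dlog x$ by $x_i\partial_ig/g$. So $x_i\partial_i$ lowers $v$ by at most $\eps$. The projector onto $F^px^\beta$ is $\prod_i(1-(x_i\partial_i-\beta_i)^{p-1})$, which lowers $v$ by at most $n(p-1)\eps$. Iterating gives the first inequality. The second follows from $x^\alpha D_\alpha g=\sum\binom\beta\alpha x^\beta g_\beta^q$, with $|\alpha|<q\le p|\alpha|$. For the last assertion, apply the first inequality to polynomials in $x$ of degree less than $q$.
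\end{proof}

Suppose that $x$ are \'etale coordinates on an affine variety and $g$ is regular. Applying the lemma to the divisors at infinity gives Eisenstein's estimate:
\begin{equation}\label{eisenstein}
D_\alpha g\text{ has degree at most }C(|\alpha|+1)\text{ in fixed generators.}
\end{equation}

Let $B\subset F$ be a finitely generated $k$-algebra. Call $(F,\eta,B)$ an \emph{lc triple} if $A_\eta(v)\ge0$ for all divisorial $v$ with $v(B)\ge0$.

\begin{lemma}\label{density}
For an lc triple, $A_\eta(v)\ge0$ for every valuation with $v(B)\ge0$.
\end{lemma}
\begin{proof}
Otherwise we can choose $x$ and a rational number $\rho>npA_{\dlog x}(v)$ such that $v(g_0)/r+n\rho<0$, where $g_0=\eta/(\dlog x)^r$. Let $\Sigma\subset F^\times$ be a finite set of field generators containing $x$, $g_0$ and generators of $B$. For $g\in\Sigma$ the Taylor series $\mathsf T(g)=\sum x^\alpha D_\alpha g\,\xi^\alpha$ converges on the polydisc $v(\xi_i)\ge\rho$, with strictly dominant constant term.

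This property persists for valuations near $v$ in the topology of pointwise convergence. Indeed, $\mathsf T(g)$ is a simple root of a polynomial over $F[\xi]$. A long truncation satisfies the hypothesis of Newton's lemma, which consists of finitely many strict inequalities.

Among the nearby valuations there is a $\QQ$-valued divisorial $v_1$ with $v_1(B)\ge0$. To find it, rescale a divisorial valuation with the same centre as $v$ on a sufficiently high model. Let $v_2$ be the pullback under $\mathsf T$ of the Gauss valuation of the polydisc over $v_1$. It agrees with $v_1$ on $\Sigma$. It is divisorial or trivial, being the restriction of a divisorial valuation on a finite extension of $F(\xi)$.

The operators $\xi_i\partial/\partial\xi_i$ do not lower the Gauss valuation, and $\dlog x$ pulls back to $\prod\frac{\xi_i}{1+\xi_i}\dlog\xi$. Hence $v_2(\dlog y/\dlog x)\ge-n\rho$ for all coordinates $y$. Thus $A_\eta(v_2)<0$, a contradiction.
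\end{proof}

\subsection{Filtrations stable under the Cartier operator}
Fix a nonzero $n$-form $\omega$ and write $\eta=\gamma\omega^r$. With $\mathsf C$ the Cartier operator, put
\[
\psi_e(g)=\mathsf C^e(\gamma^{-j}g\omega)/\omega,\qquad j=\lceil(q-1)/r\rceil .
\]
Let $B_0\subset B\subset F$ be rings with fraction field $F$, not necessarily Noetherian, such that $k\subset B$ and $\psi_e(B)\subset B$ for all $e\ge1$.

An \emph{order function} is a map $o\colon B\to\ZZ\cup\{\infty\}$ with $o(0)=\infty$, $o(B_0)\ge0$, $o(g-h)\ge\min(o(g),o(h))$ and $o(gh)\ge o(g)+o(h)$. For $a\in\ZZ$, it is \emph{$a$-stable} if $o(\psi_eg)\ge\lfloor o(g)/q\rfloor-a$ for all $g$ and $e\ge1$. Put $\nu(g)=\lim o(g^N)/N$.

\begin{lemma}\label{shilov}
There is a nonzero $h_*\in B_0$ such that every $a$-stable $o$ has the following properties.
\begin{enumerate}
\item $o(h_*g)\ge\nu(g)-a-1$ for all $g\in B$.
\item If $h\in h_*B$ and $\nu(h)<\infty$, there is a valuation $u\ge o$ of $F$ with $u(h)=\nu(h)$, such that $A_\eta(u)\le b$ whenever $a<b\in u(F^\times)+\ZZ$. In particular, $A_\eta(u)\le a+1$.
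\end{enumerate}
The valuation $u$ is trivial on $k$ if $k\subset B_0$. If $B_0,B,\eta,\omega$ are graded, $h_*$ can be chosen homogeneous.
\end{lemma}
\begin{proof}
For coordinates $x$, write $\omega=g_x\dlog x$ and $b_e=\gamma^jg_x^{q-1}$. Then $\psi_e(b_e)=1$. For one choice of $x$, take $0\ne J_0\in B_0$ with $J_0\gamma,J_0g_x\in B_0$, and put $J=J_0^2$. We have $Jg=\psi_e(J^qb_eg^q)$ with $J^qb_e\in B_0$. Letting $e\to\infty$ gives $o(Jg)\ge\nu(g)-a-1$. Therefore $\mu=\nu$ satisfies
\begin{equation}\label{stable}
\mu(g)>ql+a+1\ \Longrightarrow\ \mu(\psi_e(Jg))\ge l-a\qquad(l\in\ZZ).
\end{equation}
Choose $h_*\in JB_0$ and a finitely generated $k$-algebra $h_*\in B'\subset B$ with fraction field $F$. We require that $B'[1/h_*]$ is smooth, and that on it $\omega$ is a generator and $\gamma,J$ are units. Then (1) holds.

Consider superadditive ultrametric functions $\mu\ge\nu$ with $\mu(g^N)=N\mu(g)$ and $\mu(1)=0$. When $\mu(h')<\infty$, the increasing limit
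\[
\mu_{h'}(g)=\lim_N\big(\mu(gh'^N)-N\mu(h')\big)
\]
is another such function. It inherits \eqref{stable}: apply \eqref{stable} to $gh'^{qN}$ and $l+\lfloor N\mu(h')\rfloor$, along a sequence of $N$ for which the fractional part of $N\mu(h')$ tends to zero.

Start from $\nu_h$. By Zorn's lemma there is a maximal such function $u$ satisfying \eqref{stable} and $u(hg)=\nu(h)+u(g)$. Maximality gives $u_{h'}=u$ whenever $u(h')<\infty$, so $u$ is multiplicative. The prime ideal $\{u=\infty\}$ avoids $h_*$ and is stable under all $\psi_e(J\,\cdot)$. It is zero, because $B'[1/h_*]$ is strongly $F$-regular. So $u$ is a valuation, and the same limiting argument extends \eqref{stable} to $F$.

Suppose that $u(g)<l-a$. For any coordinates $x$, the element $g^qb_e/J$ is sent to $g$, so its value is at most $ql+a+1$. Dividing by $q$ and letting $e\to\infty$ gives $\frac1ru(\eta/(\dlog x)^r)\le l-u(g)$.
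\end{proof}

\section{Log canonical places}\label{s:places}
From now on $k$ is algebraically closed. An \emph{lc place} of an lc triple is a place $O\supset B$ such that $\eta/(\dlog x)^r\notin\fm_O$ for all coordinates $x$. Any larger place is again an lc place. A log canonical pair gives lc triples by taking affine charts and generators of $r(K_X+\Delta)$.

We use the following theorem of Knaf and Kuhlmann \cite{KK}. An Abhyankar place $O$ has a smooth centre $\xi$ on some model, with $k(\xi)$ the residue field of $O$ and with regular parameters whose values form a basis of the value group. Finitely many given elements of $O$ can be made monomials in these parameters times units. We call such a model \emph{adapted}.

\begin{lemma}\label{snc}
Let an lc place $O$ have centre $\xi$ on a smooth model, where $B\subset\cO_\xi$ and $\dv\eta$ has snc support.
\begin{enumerate}
\item $O$ is Abhyankar and $\xi$ is the generic point of a stratum. Moreover $\eta$ is a unit times $(\dlog t\wedge\dlog y)^r$, where $t$ are regular parameters and $y$ lifts coordinates of $k(\xi)$.
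\item With $\eta_\xi$ the residue and $\bar B$ the image of $B$, the triple $(k(\xi),\eta_\xi,\bar B)$ is lc.
\item If the model is adapted, a place $B\subset O'\subset O$ is an lc place if and only if $O'/\fm_O$ is an lc place of this triple.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to a unit, $\eta=\prod t_i^{a_i}(\dlog t\wedge\dlog y)^r$ with all $a_i\ge0$. As $O$ is an lc place, all $a_i=0$. Lemma \ref{components} now gives (1).

For (2), let $v$ be divisorial on $k(\xi)$ with $v(\bar B)\ge0$, and choose $y$ with $A_{\dlog y}(v)=0$. By \eqref{eisenstein}, for $\lambda\gg0$ the formula
\[
v_\lambda(g)=\min_\alpha\big(v(D_\alpha g|_\xi)+\lambda|\alpha|\big)
\]
defines a valuation on an affine neighbourhood of $\xi$. Here the derivatives are taken in $t$. We have $v_\lambda(B)\ge0$, and logarithmic derivations in $t,y$ do not lower $v_\lambda$. So $A_{\eta_\xi}(v)=A_\eta(v_\lambda)\ge0$.

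For (3), every element of $F^\times$ is a monomial in $t$ times a unit of $O$. Hence the residue of $\dlog x/(\dlog t\wedge\dlog y)$ is an integral combination of ratios $\dlog y'/\dlog y$ on $k(\xi)$. Each such ratio occurs, for $x=(t,y')$.
\end{proof}

Let $\KK=k((\pi^{\mathbb R}))$ be the field of Hahn series, with valuation ring $\OO$ and maximal ideal $\fm$. It is algebraically closed and spherically complete.

\begin{lemma}\label{tame}
Let $F/\KK$ be a function field of transcendence degree $n$, with $p>(n+1)!$. Let $v$ extend the valuation of $\KK$, with residual transcendence degree $l$. Then there are coordinates $y$ and a finite set $\Sigma\subset F^\times$ with these properties:
\begin{enumerate}
\item $y_1,\dots,y_l$ have algebraically independent residues;
\item $F/\KK(y)$ is tamely ramified at each valuation agreeing with $v$ on $\KK(y_1,\dots,y_l)$ and on $\Sigma$.
\end{enumerate}
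\end{lemma}
\begin{proof}
Embed a model of $F$ in $\mathbb P^N$ by a high multiple of an ample divisor, and let $\delta$ be its degree. As the multiple grows, $\delta/(N+1)\to n!$. So we may assume that $(n+1)\delta<p(N+1)$. We may also assume that the space of sections contains $1$ and lifts of a residual transcendence basis.

A $v$-orthonormal basis gives a flat model in $\mathbb P^N_\OO$. The centre $V$ of $v$ has dimension $l$. It spans $\mathbb P^N_k$, since the residues of the basis are linearly independent. Let $\mu$ be the multiplicity of the special fibre along $V$.

Take $N+1$ independent points of $V$ as coordinate points. Degenerate the special fibre under the torus to a sum of $\delta$ coordinate $n$-planes. Multiplicities at the coordinate points do not drop, and each plane contains $n+1$ of them. Thus $(N+1)\mu\le(n+1)\delta$, so $\mu<p$.

Let $y_1,\dots,y_l$ lift coordinates of $k(V)$. Let the remaining $y_i$ lift a minimal reduction of the maximal ideal of the special fibre at $V$. The map $y$ to $\mathbb A^n_\OO$ is finite on strict henselisations at the generic point of $V$, and has degree $\mu$ on special fibres. Its generic degree is also $\mu$, because a finite torsion-free module over the valuation ring at the generic point of the special fibre is free.

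So for any valuation centred at $V$, the field $F$ generates an extension of degree less than $p$ of the strict henselisation of $\KK(y)$. Such an extension is tame. Take for $\Sigma$ the generators of an affine chart and lifts of equations of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abhyankar}]
We prove the assertion for lc triples of transcendence degree $n\le d$. By Lemma \ref{snc} and induction on $n$, it suffices to treat rank one. So let $v(B)\ge0$ and $A_\eta(v)=0$, and suppose that $v$ is not Abhyankar.

Extend scalars to $\KK$, using the tensor product valuation. Its residual transcendence degree $l$ is less than $n$. Derivations keep their norms, so $A_\eta(v)$ is still zero. Choose $y$ as in Lemma \ref{tame} and put $E=\KK(y_1,\dots,y_l)$.

If $v(g)=0$, there is a monic polynomial $Q_g$ over the valuation ring of $E$, with unit constant term, such that $v(Q_g(g))>0$. Any extension $w$ of $v|_E$ with $w(Q_g(g))>0$ has $w(g)=0$. Rescaling by $\KK^\times$, we see that an extension of $v|_E$ close enough to $v$ \emph{agrees} with $v$ on any prescribed finite set.

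Let $\omega$ be a constant multiple of $dy_1\wedge\dots\wedge dy_n$ with $A_\omega(v|_{\KK(y)})=0$. Its Cartier operators act on $B'=E[y_{l+1},\dots,y_n]$. They satisfy $v(\psi_eg)\ge v(g)/q$, by Lemma \ref{components} with $\eps\to0$. They also satisfy $\deg\psi_eg\le(\deg g)/q-1/2$, where $\deg$ is the degree in $y_n$.

For $\eps>0$, let $\fa_t$ be the additive span of the $g\in B'$ with
\[
v(g)-\eps\deg g\ge\eps t/4 .
\]
This defines a $(-2)$-stable order function bounded above by $4v/\eps$. After rescaling, Lemma \ref{shilov} gives a valuation $u_\eps\ge v-\eps\deg$ with $A_\omega(u_\eps)<0$. It extends $v|_E$. The polynomials $Q_g$ show that $u_\eps\to v|_{\KK(y)}$ as $\eps\to0$.

By continuity of roots, there are extensions $w_\eps\to v$. For small $\eps$, the extension $w_\eps$ is tame and agrees with $v$ on $\eta/\omega^r$ and on generators of $B$. Tame extensions do not change $A_\omega$; see \cite[Section 5]{Tem}. Indeed, neither an unramified extension nor the extraction of prime-to-$p$ roots enlarges the module generated by logarithmic differentials. Therefore
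\[
A_\eta(w_\eps)=A_\omega(u_\eps)+\tfrac1rv(\eta/\omega^r)<\tfrac1rv(\eta/\omega^r)\le A_\eta(v)=0.
\]
The restriction of $w_\eps$ to the original field contradicts Lemma \ref{density}.
\end{proof}

\section{The canonical algebra}
\begin{setting}\label{setting}
The field $k$ is uncountable and algebraically closed, $Z=\Spec R_0$, and $K=k(X)$. Let $W\subset Z$ be the image of the flipping locus. We assume that an lc place is Abhyankar whenever it is contained in a nontrivial place centred outside $W$.
\end{setting}

Take $r$ with $r(K_X+\Delta)$ Cartier, and a rational $r$-canonical form $\eta$. Put
\[
D=\dv\eta+r\Delta,\qquad R_m=H^0(X,mD)\subset K,\qquad\cR=\bigoplus_{m\ge0}R_mz^m .
\]
For $v$ centred on $Z$, define $\sigma(v)=\inf_{m>0}v(R_m)/m$ and
\[
A^+(v)=A_\eta(v)+\sigma(v)/r .
\]
This is the log discrepancy that $v$ would have on the flip. It does not depend on $\eta$.

\begin{lemma}\label{gain}
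We have $0\le A_\eta(v)-v(D)/r\le A^+(v)$ and $v(I_W)\le CA^+(v)$.
\end{lemma}
\begin{proof}
In view of Lemma \ref{density}, it suffices to prove $\sigma(v)+v(D)\ge\eps v(I_W)$ for some $\eps>0$. Let $-lD$ be very ample, and put $\mathfrak n_m=R_{lm}H^0(-lmD)\subset R_0$. Then $v(\mathfrak n_m)/(lm)\to\sigma(v)+v(D)$.

The fibre over any scheme point of $W$ has two distinct closed points. Choose divisorial valuations $v_1,v_2$ centred at them, and $g\in H^0(-lD)$ vanishing at the first point only. Elements of $g^mR_{lm}\subset R_0$ have $v_1\ge m$. By Izumi's theorem \cite{HS}, divisorial valuations with the same centre on a normal variety are linearly comparable. Hence $v_2(\mathfrak n_m)\ge\eps m$, and a similar bound holds for every divisorial valuation with this centre on $Z$.

Apply this to the Rees valuations of $I_W$. It shows that $\mathfrak n_m$ lies in the integral closure of $I_W^{\lfloor\eps m\rfloor}$ for some $\eps>0$.
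\end{proof}

\subsection{Charts}
Let $\mathfrak B=\{v:A^+(v)\le1\}$. For an ultrafilter $\fu$ on $\mathfrak B$, put
\[
O_\fu=\{g\in K:\lim\nolimits_\fu v(g)>-\infty\}.
\]
By Lemma \ref{gain}, this is an lc place, possibly trivial, centred outside $W$. So it is Abhyankar. A statement holds \emph{near} $\fu$ if it holds on a member of $\fu$. The space of ultrafilters is compact, so an estimate valid near every $\fu$ holds uniformly on $\mathfrak B$.

In particular, there are finitely many smooth affine models over $Z\setminus W$ such that each $O_\fu$ is centred on one of them. We may assume that they carry \'etale coordinates and that their crepant boundaries are snc. By Lemma \ref{snc}, the $O_\fu$ have only finitely many centres on $Z$.

Choose $0\ne c\in I_W$ nonzero at these centres, such that $r(K_X+\Delta)$ is trivial on $U=\{c\ne0\}$. Then $v(c)$ is bounded on $\mathfrak B$. By homogeneity,
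\begin{equation}\label{cbound}
v(c)\le CA^+(v).
\end{equation}
Choose $\eta$ so that $D$ is effective and supported on $\{c=0\}$. Thus $R_m\subset R_{m+1}\subset\cO(U)$.

Take a normal blow-up of $Z$ on which generators of the rings of all the charts define morphisms to $\mathbb P^1$. Cover the loci where it maps to a chart by finitely many affine sets $\{s\ne0\}$, each mapping to one chart. We take all $s$ in a single ideal $\mathfrak j\subset R_0$ defining the blow-up. Put $\fc=\mathfrak j^N$ for $N\gg0$, and
\[
\cS_{m,j}=\{g\in R_m:\ord_Eg\ge j\ord_E\fc\ \text{ for all }E\},\qquad
\cS=\bigoplus_{m,j\ge0}\cS_{m,j}z^mz'^j .
\]
Here $E$ runs over the divisors over $U$ of log discrepancy zero.

Suppose that $O_\fu$ is centred in $\{s\ne0\}$, and put $c_0=(cs)^N$. Then $\fc O_\fu=c_0O_\fu$. In the coordinates $x'$ of the corresponding chart,
\begin{equation}\label{trace}
c_0g_\beta\in\cS_{m,1}\quad\text{for all }q,m\text{ and }g\in R_{qm}.
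\end{equation}
Indeed, $g_\beta$ is regular on $\{cs\ne0\}$. Along the finitely many remaining divisors of $X$ and of the blow-up, Lemma \ref{components} gives $\ord g_\beta\ge(\ord g)/q-C$.

Fix also coordinates $x\subset R_0$, and write $\omega=dx_1\wedge\dots\wedge dx_d$ and $\eta=\gamma\omega^r$. On $K(z)$ we use the operators $\psi_e$ attached to
\[
\Omega=z^{-1}\eta\,(\dlog z)^r\quad\text{and}\quad\omega\wedge\dlog z .
\]
On $K(z,z')$ we append $\dlog z'$ to both forms.

These operators preserve $\cR$ and $\cS$. They send degree $qm-\lceil(q-1)/r\rceil$ to degree $m$ and kill the other degrees. Recall that $A_{\mathsf C\omega'}(\ord_E)\ge A_{\omega'}(\ord_E)/p$. For a divisor on $X$ with coefficient $\delta$ in $\Delta$, this shows that the image has order at least
\[
-m\ord D-(1-\delta)(1-1/q)>-m\ord D-1 .
\]
Along the divisors defining $\cS$, it gives $\ord\psi_eg\ge(\ord g)/q$.

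Let $u$ be a valuation nonnegative on $\cR$ or $\cS$, and let $v=u|_K$. Its \emph{slope} is $s(u)=u(z)+\sigma(v)\ge0$. The definitions give
\begin{equation}\label{slope}
A^+(v)\le A_\Omega(u)+s(u).
\end{equation}

\subsection{Estimates near an lc place}
Fix $\fu$ with $O_\fu\ne K$. Choose an adapted model $\Spec Q$ over $\{cs\ne0\}$, with parameters $t$ and stratum $S=\{t=0\}$. We arrange that $c_0=t^\kappa\cdot(\text{unit})$. We also make the following functions monomials times units: $\gamma$, and finitely many elements of $R_0$ whose initial forms generate the graded field of $O_\fu$. Put
\[
\cG_{\theta,m}=\{(g/t^\theta)|_S:g\in R_m\cap t^\theta Q\},\qquad\cG=\bigoplus\cG_{\theta,m}t^\theta z^m .
\]
The ring $\cG$ has fraction field $k(S)(t,z)$. The Cartier operator commutes with taking leading terms. So $\cG$ is stable under the operators $\psi_e$ attached to the leading forms of $\Omega$ and $\omega\wedge\dlog z$.

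\begin{lemma}\label{leading}
There is a graded algebra $\bigoplus\cT_mz^m$ of nonzero finite $R_0$-modules $\cT_m\subset Q/(t)$, and there are $e_0,\dots,e_a\in k(S)^\times$ and $\theta_0,m_0$, such that for all $m$
\[
c^C\cT_{m+1}\subset\cT_m,\qquad e_0\cT_m\subset\cG_{\theta_0,m+m_0},\qquad\cG_{\kappa,m}\subset\sum_{i\ge1}\cT_me_i .
\]
\end{lemma}
\begin{proof}
Let $\bar S$ be a normal model of $S$, projective over $X$. The $c$-adic order on $\cG[1/c]$ is $0$-stable. Let $\mathcal U$ be the set of valuations that Lemma \ref{shilov} provides for it. They are nonnegative on $\cG$ and have $u(c)=1$. Define
\[
\cT_m=\{g\in H^0(\bar S,mD):u(gz^m)\ge0\text{ for all }u\in\mathcal U\}.
\]

\emph{Step 1: finitely many members of $\mathcal U$ suffice.} For $u\in\mathcal U$, put $v=u|_{k(S)}$ and $b=u(z)-v(D)$. If $b\ge0$, then $u$ imposes no condition, so assume $b<0$. By Lemmas \ref{density} and \ref{snc}, $A_S(v):=A_{\eta_S}(v)-v(D)/r\ge0$. The positive number $A_S(v)-b/r$ is at most every positive value of $u$. Hence $u$ is discrete. Rescaling it to have value group $\ZZ$, we get
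\[
A_S(v)<1,\qquad -r\le b<0 .
\]
The supremum defining $A_S(v)$ is attained, so $v$ is divisorial by Lemma \ref{components}.

If no finite subset suffices, there is a sequence $u_i$ none of whose conditions is implied by the earlier ones. Take a nonprincipal ultrafilter on the indices. The place $\{g:\lim v_i(g)>-\infty\}$ is an lc place of the residue triple. It is Abhyankar by Lemma \ref{snc}(3) and Setting \ref{setting}. On its residue field, $\lim v_i$ is $\ZZ$-valued and has finite log discrepancy, so it is Abhyankar too.

Uniformise the composite place. This gives a smooth affine model over $\bar S$ on which infinitely many $v_i$ are centred, with snc crepant boundary. At such a centre,
\[
A_S(v_i)=\sum_ja_jv_i(y_j)+A_{\dlog y}(v_i).
\]
The sum is over regular parameters. Here $a_j\ge0$, and $a_j=1$ for parameters outside the boundary. The last term is a nonnegative integer, so it vanishes, and the centre is a stratum. By Lemma \ref{components}, $v_i$ is the monomial valuation with weights $v_i(y_j)$.

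By Dickson's lemma, there are $i<i'$ with the same stratum such that all the weights, and $b$, are at least as large for $i'$ as for $i$. Then the condition for $u_i$ implies that for $u_{i'}$, a contradiction.

\emph{Step 2: the first two inclusions.} Let $R'=H^0(\bar S[1/c],\cO)$. It is finite over $\cO(U)$, so it lies in $Q/(t)$. By Step 1,
\[
\cT_m=\{g\in R':v_i(g)\ge-md_i\text{ for all }i\}
\]
for finitely many divisorial $v_i$ with $v_i(c)>0$. This gives the first inclusion.

Choose a nonzero homogeneous $h\in\cG$ with $hR'\subset\cG[1/c]$. For $g\in\cT_m$, Lemma \ref{shilov}(2) gives $\nu(h_*hgz^m)\ge0$. Lemma \ref{shilov}(1) then gives $ch_*^2hgz^m\in\cG$, which is the second inclusion.

\emph{Step 3: the last inclusion.} We have $v_i(\cG_{\kappa,m})\ge-md_i-C$. For valuations from $\mathcal U$, this holds because they are nonnegative on $\cG$. For components of $\{c=0\}$, it holds because the degree $\kappa$ leading terms of regular functions on a chart of $X$ form a finite module.

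Let $k'=\operatorname{Frac}R'$, which is algebraically closed in $k(S)$. Choose $k'$-independent $e_1,\dots,e_a$ with $\cG_{\kappa,m}\subset\sum R'e_j$ for all $m$. They stay independent over the completion $\hat k'$ at $v_i$. Indeed, $k(S)\otimes_{k'}\hat k'$ is a domain, as $\hat k'/k'$ is separable. Its map to the completion of $k(S)$ preserves the independence of a lifted residual transcendence basis, so it is injective.

The coordinate functionals are therefore bounded for each $v_i$. Dividing the $e_j$ by a power of $c$ finishes the proof.
\end{proof}

\begin{proposition}\label{lipschitz}
There is $C$ such that, whenever $A^+(v)<\infty$,
\begin{align*}
v(\cS_{m,1})&\le m\sigma(v)+v(\fc)+CA^+(v),\\
v(\cS_{m,j})&\ge m\sigma(v)+j\big(v(\fc)-CA^+(v)\big).
\end{align*}
\end{proposition}
\begin{proof}
By homogeneity and compactness, it suffices to work near one $\fu$, with $C$ in place of $CA^+(v)$. There $v(c_0)-v(\fc)$ is bounded and $v(x'_i)\ge-C$.

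For large $q$, take $g\in R_{qm}$ with $v(g)\le qm\sigma(v)+q$. Some $g_\beta$ has value at most $m\sigma(v)+C$. By \eqref{trace}, the first inequality follows.

The second is clear if $O_\fu=K$. Otherwise, shrink $\Spec Q$ so that $t$ is part of a system of \'etale coordinates and the $e_i$ are units on $S$. Below, $D_\alpha$ are derivatives in $t$. Along $\fu$ we have $v(t_i)\to\infty$, while generators of $Q$ have values bounded below. By \eqref{eisenstein}, near $\fu$ the series
\[
\varrho(g)=\sum D_\alpha g\,(-t)^\alpha
\]
defines a homomorphism $Q/(t)\to\hat K_v$. Moreover $g=\sum\varrho(D_\alpha g)t^\alpha$ for $g\in Q$, and $v(\varrho R_0)\ge0$.

Put $\lambda_m=v(\varrho\cT_m)$. This sequence is subadditive, and $\lambda_{m+1}\ge\lambda_m-C$. Given $g\in R_m$ and $\alpha$, take the least $q>|\alpha|$. Then $D_\alpha g=\sum D_\alpha(x'^\beta)g_\beta^q$. By \eqref{trace} and Lemma \ref{leading}, $v(\varrho g_\beta)\ge\lambda_{\lceil m/q\rceil}-C$. Hence
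\begin{equation}\label{taylor}
v(\varrho D_\alpha g)\ge\lambda_m-C(|\alpha|+1).
\end{equation}

Choose $h\in\cT_m$ attaining $\lambda_m$, and $g\in R_{m+m_0}\cap t^{\theta_0}Q$ with leading coefficient $e_0h$. By \eqref{taylor}, the leading term of $g$ dominates once the $v(t_i)$ exceed a constant independent of $m$. Thus
\[
(m+m_0)\sigma(v)\le\lambda_m+C+v(t^{\theta_0}).
\]
Subadditivity gives $m\sigma(v)\le\lambda_m$.

Finally, $\cS_{m,j}\subset t^{j\kappa}Q$. So \eqref{taylor} yields $v(\cS_{m,j})\ge\lambda_m+j(v(t^\kappa)-C)$ for $j\ge1$, as required.
\end{proof}

\section{Zariski decomposition}\label{s:zariski}
Put $n=d+1$. Let $h_*$ be a homogeneous element as in Lemma \ref{shilov} for $\cS$, divisible by $x_1\cdots x_dz$. Let $\cM_j\subset\cR$ be the coefficient of $z'^j$ in $h_*\cS$. Write $\varphi^e(g)$ for the component $\beta=0$ of $g$ at level $q$, in the coordinates $(x,z)$. Define
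\[
\tau=\bigcup_e\varphi^e(\cM_q)=\bigoplus\tau_mz^m .
\]
The union is increasing, and $\tau$ is a nonzero graded $\cR$-module. Fix $m_1$ and $0\ne g_1\in\tau_{m_1}$.

By Lemma \ref{components}, there is $0\ne c_1\in R_0$ with $c_1g_\beta\in R_m$ for all $g\in R_{qm}$, now in the coordinates $x$. In particular $c_1\tau\subset\cR$. Let $U^\circ\subset U$ be a smooth affine open set on which $x$ is \'etale and $x_i,\gamma,c_1,g_1$ are units.

An \emph{arc} is a $k[[\pi]]$-point of $Z$ whose generic point lies in $U^\circ$. We write $w$ for the order along it, and define $\sigma(w)$ as before. Expanding in $q$-th powers as above gives
\begin{equation}\label{arcs}
w(R_m)\le m\sigma(w)+C_w,\qquad w(D_\alpha\tau_m)\ge m\sigma(w)-C_{w,\alpha}.
\end{equation}
For irrational $b>-\sigma(w)$, extend the arc by $z=\pi^b$. This gives a $\KK$-point of $U^\circ\times\mathbb G_m$. Denote its ideal by $I$, and keep the letter $w$ for the order of a function at this point. Subscripts such as $\ge\mu$ refer to the degree in $z$.

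\begin{lemma}\label{jets}
For integers $\mu\ge0$ and $l\ge1$ there is $M(\mu,l)$, independent of the arc and of $b$, such that
\[
\tau_Nz^N\subset I^l+\tau_{\ge\mu}\otimes\fm\qquad\text{for }N>M(\mu,l).
\]
If $v(R_m)\le m\sigma(v)+Cv(c)$ for all $v$ and $m$, we can take $M(0,l)=C'l$.
\end{lemma}
\begin{proof}
In each $z'$-degree $j$, define
\[
\fa_{t,j}=\cS_{\ge\mu t,j}\cap\big(I^t+\cS_{\ge\mu t,j}\otimes\fm\big).
\]
These spaces give an order function $o$ on $\cS$. It is $n$-stable, since $\psi_e(I^t)\subset I^{\lfloor t/q\rfloor-n}$. An $\OO$-submodule of $\KK^a$ has reduction of dimension at most $a$. Hence
\begin{equation}\label{colength}
\dim_k\cS_{\ge\mu t,j}/\fa_{t,j}\le t^n .
\end{equation}
The spaces $\fa_{t,j}$ are graded in $z$. Indeed, characters of $\mathbb R/\ZZ$ act on $\KK$, fix the arc, and multiply $\pi^b$ by arbitrary elements of $k^\times$.

Let $g\in\cM_q$ have degree $qN$, and put $L=l+n+1$. We claim that $\nu(gz'^q)\ge qL$ for large $N$. If this value is finite, it equals $u(gz'^q)$ for a valuation $u\ge o$ with $A_\Omega(u)\le n+1$. Put $s=s(u)$ and $s'=u(\fc z')\ge0$. By \eqref{slope} and Proposition \ref{lipschitz},
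\begin{equation}\label{lower}
u(gz'^q)/q\ge Ns+s'-C\max(1,s).
\end{equation}
This proves the claim for large $N$, unless $s\le1$ and $s'\le C+L$.

In that case Proposition \ref{lipschitz} gives $u(\cS_{m,1}z^mz')\le ms+2C+L$. Fix an integer $t>2C+L+1$. Each $m$ with $\mu t\le m\le1/s$ contributes to \eqref{colength} for $j=1$. So $s$ is bounded below by a positive constant depending only on $\mu$ and $l$. The claim follows from \eqref{lower}.

Under the additional hypothesis, take $\mu=0$ and count in degree $j=0$, using \eqref{cbound}. The lower bound for $s$ is then independent of $s'$ and $l$, so $N>C'l$ suffices.

Finally, for large $q'=p^{e'}$ the claim gives $o((gz'^q)^{q'-1})\ge(l+n)qq'$. Multiply the resulting decomposition by $g$ and apply $\varphi^{e+e'}$. This shows that $\varphi^e(g)=\varphi^{e+e'}(g^{q'})$ lies in $I^l+\tau_{\ge\mu}\otimes\fm$.
\end{proof}

\begin{lemma}\label{recurrence}
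The number $\inf_{m\ge\mu}(w(\tau_m)-m\sigma(w))$ is independent of $\mu$.
\end{lemma}
\begin{proof}
Put $s=b+\sigma(w)>0$ and $x_n=z$. Let $h\in\tau$ be homogeneous with $w(h)<\infty$. We can write $h=\varphi^{e_0}(x_1\cdots x_ng)$ with $g\in\cM_{q_0}$, by replacing a preimage of $h$ by its $p$-th power.

Let $q=q_0q'$, and let $\Lambda$ be the image of $\cM_q\otimes\OO$ modulo the Frobenius power $I^{[q]}$. It has rank at most $q^n$. It is finitely generated, since by \eqref{arcs} the jets of high degree elements tend to zero. Consider the $\OO$-linear map
\[
\lambda\colon\Lambda\to\KK^{q'^n},\qquad a\mapsto\big(\varphi^e(x^\beta a)^q\bmod I\big)_{0\le\beta_i<q'} .
\]
The elements $g^{q'}\prod x_i^{q'-\beta_i}$ show that $\lambda(\Lambda)\supset\pi^{qw(h)}\OO^{q'^n}$.

By \eqref{arcs}, there is $a\in R_{q\mu}z^{q\mu}$ with $w(a)\le q\mu s+C_w$. The entries of $\lambda(a\Lambda)$ have order at least $qw(\tau_{\ge\mu})$. The determinant of multiplication by $a$ has order at most $q^nw(a)$. Comparing indices of lattices,
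\[
q'^nq\big(w(\tau_{\ge\mu})-w(h)\big)\le q^n(q\mu s+C_w).
\]
Let $q'\to\infty$, and then $s\to0$.
\end{proof}

We need an elementary estimate. Let $\Gamma$ be a complete curve on a smooth variety, and let $y\in\Gamma$. There is $\delta>0$ such that every nonzero section $g$ of any line bundle $L$ satisfies
\begin{equation}\label{curve}
\ord_\Gamma g\le\ord_yg\le\delta\ord_\Gamma g+L\cdot\Gamma .
\end{equation}
For the second inequality, blow up points to make $\Gamma$ smooth. The leading term of $g$ is then a section of $\operatorname{Sym}^{\ord_\Gamma g}(N_\Gamma^\vee)\otimes L$. Its order at $y$ is bounded by filtering $N_\Gamma^\vee$ by line bundles.

\begin{proposition}\label{zariski}
There are a normal projective birational model $Y\to X$ and an effective $\QQ$-Cartier divisor $P$ on $Y$, nef over $Z$ and supported on $\{c=0\}$, such that $R_m=H^0(Y,mP)$ for all $m$.
\end{proposition}
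\begin{proof}
Apply Lemma \ref{jets} with $l=1$, and let $b\to-\sigma(w)$. It shows that the infimum in Lemma \ref{recurrence} is attained in $[\mu,M(\mu,1)]$. So there are two disjoint finite intervals $J_1<J_2$ in $[m_1,\infty)$, independent of $w$, in both of which it is attained. Equivalently,
\[
\sigma(w)=\min_{m'\in J_2}\max_{m\in J_1}\frac{w(\tau_{m'})-w(\tau_m)}{m'-m}.
\]
On a suitable blow-up $Y$, the right side equals $-w(P)$ for a $\QQ$-Cartier divisor $P$. Testing on arcs gives $0\le P\le D$ and $R_m\subset H^0(mP)$. Hence $R_m=H^0(mP)$.

Suppose that $P\cdot\Gamma<0$ for a complete curve $\Gamma$ on a smooth alteration \cite{dJ}. By \eqref{curve}, all sections of $mP$ vanish along $\Gamma$ to order at least $\eps m$. An arc through a point of $\Gamma$ then has $\sigma(w)>-w(P)$, a contradiction.
\end{proof}

\section{Semiampleness}\label{s:semiample}
\subsection{Extending the positive part}
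\begin{lemma}\label{descent}
The divisor $P$ descends to a normal blow-up $Y_0\to Z$ that is an isomorphism over $U$.
\end{lemma}
\begin{proof}
Two Puiseux arcs of $Y$ with the same image in $Z$, generically in $U$, give $P$ the same order. Indeed, their generic points are joined by a chain of curves in a geometric fibre. On a regular model of each curve, $P$ is a nef divisor in the special fibre, so it is a multiple of that fibre by Zariski's lemma. Thus the two pullbacks of $P$ agree on the normalisation of each component of $Y\times_ZY$ not contained in $\{c=0\}$.

Let $O$ be a local ring of the inverse limit of the allowed blow-ups, with $c$ in its maximal ideal. Put $\mathfrak p=\bigcap c^iO$. Finitely generated ideals containing a power of $c$ are principal. So $O/\mathfrak p$ is a valuation ring, and every element outside $\mathfrak p$ divides a power of $c$.

For each place $V$ of $K$ dominating $O$, the valuation ring $V/\bigcap c^iV$ extends $O/\mathfrak p$. Any two extensions embed in a common one. By the first paragraph, the value of $P$ on it equals the value on a fixed lift of $\Spec O/\mathfrak p$ to $Y$ over a finite extension.

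Hence there are $N>0$ and $g\in O\setminus\mathfrak p$ such that $NP-\dv g$ avoids the centres of all such $V$. By compactness of the Riemann--Zariski space, $NP=\dv g$ over a neighbourhood of the given point on some blow-up. Finitely many such neighbourhoods cover the inverse limit.
\end{proof}

Replacing $r$ by a multiple, we assume that $P$ is Cartier on $Y_0$. We next realise $\cR$, up to a bounded error, as the restriction of a ring that admits differentiation.

Choose $G\ge P$ supported on $\{c=0\}$, with $-G$ and $P-G$ very ample. Embed $Z\subset\mathbb A^N$ with ideal $I_Z$, and lift $c$. Blow up the preimages of the ideals $H^0(-G)$ and $H^0(P-G)$. The resulting variety contains $Y_0$, and $P$ and $G$ extend to it. Let $\tilde Y$ be the main component of its base change to
\[
\Spec\cO(\mathbb A^N)[I_Z/c^\lambda],\qquad\lambda\gg0 .
\]
Then $\tilde Y$ also contains $Y_0$. In the blow-up of $\mathbb A^N$, the ideal of $Y_0$ is the $c$-saturation of $I_Z$. Therefore $\{c=0\}\subset\tilde Y$ maps into $Y_0$. It follows that $P$ is relatively nef on $\tilde Y$, and $-G$ is relatively ample.

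By relative Fujita vanishing \cite{Klr}, we may replace $G$ by a multiple so that $mP-G$ is globally generated on $\tilde Y$ for all $m\ge0$. Restricting to $Y_0$ gives
\begin{equation}\label{uniform}
v(R_m)\le m\sigma(v)+Cv(c).
\end{equation}
So the last assertion of Lemma \ref{jets} applies.

Let $\tilde\cR\subset\cO(\mathbb A^{N+1})[1/c]$ be the section ring of $P$ on the normalisation of $\tilde Y$, with $z$ as the last coordinate. It restricts into $\cR$. It is cut out by finitely many divisorial valuations positive on $c$. By Lemma \ref{components}, there is $\lambda\ge2$ such that
\begin{equation}\label{derivatives}
c^{\lambda|\alpha|}D_\alpha\tilde\cR\subset\tilde\cR
\end{equation}
for the Hasse derivatives of $\mathbb A^{N+1}$. We may assume that $c^\lambda$ times each coordinate lies in $\tilde\cR$.

\subsection{Complete curves in the total space}
Let $Y'\to Y_0$ be a generically \'etale projective alteration with $Y'$ smooth \cite{dJ}. Put $T=\Spec_{Y'}\bigoplus_{m\ge0}\cO(mP)$. Let $\bar T$ be the associated $\mathbb P^1$-bundle. Its divisor at infinity $E$ is nef over $Z$.

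\begin{lemma}\label{covering}
Let $V\subset Y'$ be a complete subvariety of dimension $a>0$ with $P^a\cdot V=0$. Then every point $y\in T|_V$ outside the zero section lies on a complete curve in $T|_V$.
\end{lemma}
\begin{proof}
Choose an arc in $Y'$ through the image of $y$. By Lemma \ref{jets} and Nakayama's lemma, the image of $\tau\otimes\OO$ modulo $I^l$ is generated in degrees at most $C'l$.

In the coordinate $z/\pi^b$, the lattice of jets in degree $m$ depends on $b$ only through the factor $\pi^{bm}$. So the conclusion persists as $b\to w(P)$. It also persists if $\pi^b$ is multiplied by a unit. It therefore applies to an $\OO$-point of $T$ reducing to $y$.

Multiply by $c_1$ and reduce modulo $\fm$. For large $m$ and each $h\in R_{m-m_1}$, we obtain a function
\[
c_1g_1hz^m+(\text{terms of lower degree})\in\cR
\]
of multiplicity at least $\eps m$ at $y$. View these functions as sections of $mE$. By \eqref{uniform}, at each point of $E$ one of them has multiplicity at most $k_0$, where $k_0$ is independent of $m$.

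Take $m$ divisible by a power of $p$ exceeding $k_0$. Differential operators of order at most $k_0$ then act on $\cO(mE)$. Applying them to our sections gives an ideal $\mathfrak d$ with three properties. It is trivial along $E$. It has multiplicity at least $\eps m-k_0$ at $y$. And $\mathfrak d(mE+H)$ is globally generated, for a fixed ample $H$.

If $y$ were an isolated zero of $\mathfrak d$ on $\bar T|_V$, intersecting $a+1$ general sections would give
\[
(\eps m-k_0)^{a+1}\le(mE+H)^{a+1}\cdot\bar T|_V=O(m^a).
\]
This fails for large $m$. So the zero set contains a curve through $y$, and this curve avoids $E$.
\end{proof}

Write $y\sim y'$ if two closed points of $T$ are joined by a chain of complete curves.

\begin{lemma}\label{classes}
Every equivalence class has complete closure.
\end{lemma}
\begin{proof}
We may consider the class of a point $y$ outside the zero section. Let $y'\sim y$. Unless stated otherwise, constants are independent of $y'$.

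\emph{Step 1: a common valuation.} Filter $\cR$ by
\[
\sum_{i+i'=t}\{g:\ord_yg\ge i,\ \ord_{y'}g\ge i'\}\qquad(i,i'\ge0).
\]
Fixed divisors on $T$ have bounded multiplicities. So Lemma \ref{components} shows that this filtration is $a$-stable with $a$ independent of $y'$. By \eqref{curve}, its order function is at most $C_{y'}\ord_y$.

By \eqref{uniform}, there are homogeneous $h\in\cR$ of arbitrarily large degree with $\ord_yh$ bounded. Apply Lemma \ref{shilov} to $h_*h$, with $h_*$ now chosen for $\cR$. For $h$ of large degree, the resulting valuation $u$ has slope at most one. By \eqref{cbound} and \eqref{slope},
\begin{equation}\label{common}
u\ge\ord_y,\quad u\ge\ord_{y'}\quad\text{on }\cR,\qquad u(c)\le C .
\end{equation}

\emph{Step 2: a lower bound for a colength.} Let $L\subset\mathbb A^N$ be a general linear subspace of dimension $N-d$. The map
\[
T\times L\to\mathbb A^{N+1},\qquad(y,\xi)\mapsto(\text{image of }y)+c(y)^\lambda\xi,
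\]
is generically \'etale. By \eqref{derivatives}, elements of $\tilde\cR$ pull back to functions regular along $T\times0$. Let $\tilde v_y$ be the order at $(y,0)$, and put $\fb_t(y)=\{g\in\tilde\cR:\tilde v_y(g)\ge t\}$. Its colength is at most $t^{N+1}$. We claim that
\begin{equation}\label{sum}
\dim\tilde\cR/(\fb_t(y)+\fb_t(y'))\ge\eps t^{N+1}\qquad(t\ge C).
\end{equation}

Suppose that $c^{\lambda i}g=h+h'$, where $h\in\fb_t(y)$, $h'\in\fb_t(y')$, and $g\ne0$ is a polynomial of degree at most $i$. Some $D_\alpha g$ is a nonzero constant. Apply $c^{\lambda'i}D_\alpha c^{-\lambda i}$, for a fixed large $\lambda'$. Lemma \ref{components} gives
\[
c^{\lambda'i}\in\fb_{t-Ci}(y)+\fb_{t-Ci}(y').
\]
Restricting to $Z$ and using \eqref{common}, we get $t\le C''i$. Thus polynomials of degree at most $i<t/C''$ inject into the quotient, which proves \eqref{sum}.

\emph{Step 3: conclusion.} Suppose that the closure of the class has a noncomplete component $V$. Consider
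\[
\bigoplus_mH^0(\tilde Y,mP-G)z^m\subset\tilde\cR .
\]
Its image in $H^0(V,-G)$ has infinite dimension. To see this, take in each degree a generator at a point of $\bar V\cap E$ and compare orders of poles.

So for each $t$ there is $h_t\in\fb_t(y)$ in this space whose restriction to $V$ is nonzero. Given $t_1$, choose $y'\sim y$ in $V$ at which $h_1,\dots,h_{t_1}$ are nonzero as sections of $-G$. Then $\tilde v_{y'}(h_t)\le\ord_{y'}G\le C$.

Let $\ell(t)$ be the colength of $\fb_t(y')$. Multiplication by $h_t$ and \eqref{sum} give
\[
\ell(t)\ge\ell(t-C)+\eps t^{N+1}\qquad(C\le t\le t_1).
\]
Summing these inequalities contradicts $\ell(t_1)\le t_1^{N+1}$ for large $t_1$.
\end{proof}

\begin{proposition}\label{semiample}
The divisor $P$ is semiample over $Z$.
\end{proposition}
\begin{proof}
We use three results in characteristic $p$.
\begin{itemize}
\item A nef line bundle on a projective scheme is semiample if it is so on the union of the subvarieties on which it is not big \cite{Kee}.
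\item Over an uncountable field, relative semiampleness can be checked on closed fibres. Semiampleness ignores nilpotents, and descends along proper surjections onto normal varieties \cite[Theorem 1.2 and Section 2]{CT}.
\item A finite set-theoretic equivalence relation on a scheme of finite type has a geometric quotient as an algebraic space, with finite quotient map \cite[Theorem 6]{Kol}.
\end{itemize}
It suffices to prove that $P$ is semiample on each reduced complete subscheme $F\subset Y'$. We argue by induction on $\dim F$.

Let $V$ be a component of the normalisation $F^\nu$. If $P$ is big on $V$, apply Keel's theorem and induction. Otherwise, Lemma \ref{covering} and the uncountability of $k$ give a family of curves $\mathcal C\to B$ covering $V$, with $\dim\mathcal C=\dim V$, whose generic member lifts to $T$ outside the zero section. On its normalised generic member, $-P$ has a nonzero section. Since $P$ is nef, it is trivial there.

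After flattening and alteration, we may assume that $\mathcal C$ is normal, $B$ is smooth and projective, and the fibres are connected and equidimensional. By Zariski's lemma, $P$ is $\QQ$-linearly a pullback from $B$. It is semiample on a multisection by induction. Hence it is semiample on $B$, on $\mathcal C$, and on $V$.

Let $F_1\subset F$ and $F_2\subset F^\nu$ be the conductors. Write $R(\cdot)$ for the section ring of $P$. Then
\[
R(F)=R(F^\nu)\times_{R(F_2)}R(F_1).
\]
The three rings on the right are finitely generated, and the two maps are finite. Their spectra are obtained from the corresponding total spaces by proper morphisms with connected fibres.

Consider the equivalence relation generated by $\Spec R(F_2)$ on
\[
\Sigma=\Spec R(F^\nu)\sqcup\Spec R(F_1).
\]
The fibres over one class of closed points map into a single $\sim$-class. By Lemma \ref{classes}, the class lies in the image of a complete scheme in the affine scheme $\Sigma$. So it is finite.

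The points whose class is exhausted in $i$ steps form an increasing sequence of constructible sets covering $\Sigma(k)$. As $k$ is uncountable, one of them is everything. Hence the relation is finite. Its quotient is affine by Chevalley's theorem, so $\cO(\Sigma)$ is finite over the ring of invariants.

A power of Frobenius sends the invariants into $R(F)$. Thus $R(F^\nu)$ is integral over $R(F)$, and the sections of positive degree in $R(F)$ have no common zero.
\end{proof}

\section{Existence of flips}
\begin{proof}[Proof of Theorem \ref{criterion}]
The question is local on $Z$, so we are in Setting \ref{setting}. By Propositions \ref{zariski} and \ref{semiample}, $\cR$ is the section ring of a semiample divisor. It is therefore finitely generated, and $\operatorname{Proj}\cR$ is the flip \cite[Corollary 6.4]{KM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extension of a perfect ground field preserves log canonicity and log resolutions, and finite generation descends. So we may assume that $k$ is uncountable and algebraically closed. The preceding proof uses only Setting \ref{setting}, which we verify locally on $Z$. It holds in case (2) by Theorem \ref{abhyankar}, and in case (3) by Lemma \ref{snc}(1).

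In case (1), the punctured spectrum of $Z$ at a closed point of $W$ has dimension at most three. So the pair has a projective log resolution there \cite{CP,KW}. After shrinking $Z$, this spreads out to a log resolution over $Z\setminus W$. By Lemma \ref{snc}(1), every lc place $O$ centred outside $W$ is Abhyankar.

If $O$ is nontrivial, its residue field has transcendence degree at most three. By resolution in that dimension, the lc places of the residue triple are Abhyankar as well. Lemma \ref{snc}(3) now shows that every lc place contained in $O$ is Abhyankar.
\end{proof}

\end{document}
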